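\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\allowdisplaybreaks

\newcommand{\eqdef}{\overset{\mbox{\tiny def}}{=}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\hz}{\mathring{h}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\jb}[1]{\langle #1\rangle}
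\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title[Minkowski space and the Einstein--Boltzmann system]{On the Stability of Minkowski Space for the Einstein--Boltzmann System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article concerns the open problem of the stability of Minkowski space in the presence of a gas whose particles collide. For a collisionless gas, stability is known \cite{FJS,LT}. We prove it for the Einstein--Boltzmann system with massive particles, zero cosmological constant and no symmetry. The cross section has an angular cutoff, and it includes hard spheres. The data are small, decay polynomially in the momentum, and are Kerr data outside a ball. We show that they have a future causally geodesically complete development, in which the curvature decays and the distribution function scatters. The same proof gives the future stability of the Milne model. The differential of the \textit{center-of-momentum} collision map was computed exactly by Chapman, Jang and Strain \cite{CJS}. Along a Lorentz boost the singular terms in that differential cancel, and at a fixed scattering angle the Jacobian has an explicit lower bound. These two facts give collision estimates which remain uniform as the gas expands and cools.
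\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

The Einstein--Boltzmann system is the basic kinetic model of a self-gravitating gas with binary collisions \cite{BCB,LR}. Its unknowns are a Lorentzian metric $\bg$ and a function $f\ge0$ on the mass shell. We set the speed of light, the particle mass and $8\pi G$ equal to one. In an orthonormal frame $e_0,\dots,e_3$ a momentum is $p^\alpha e_\alpha$, where $p\in\R^3$ and $p^0=\sqrt{1+|p|^2}$. We write $\hat p=p/p^0$. Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$.

Let $D$ be the Levi-Civita connection and $\Gamma_{\alpha\mu\nu}\eqdef\bg(D_{e_\alpha}e_\nu,e_\mu)$. The system is
\begin{equation}\label{EB}
\begin{gathered}
\mathrm{Ric}-\tfrac12\,\mathrm{Scal}\,\bg=T,\qquad
T^{\alpha\beta}\eqdef\int_{\R^3}f\,p^\alpha p^\beta\,\frac{dp}{p^0},\\
\frac{p^\alpha}{p^0}\left(e_\alpha f-\Gamma_{\alpha j\beta}\,p^\beta\partial_{p^j}f\right)=Q(f,f).
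\end{gathered}
\end{equation}
The collision operator $Q=Q^+-Q^-$ is that of special relativity:
$$
Q(F,G)=\int_{\R^3}dq\int_{\Sp}dw\;v_\phi\,\sigma(g,\vartheta)\left[F(p')G(q')-F(p)G(q)\right].
$$
The relative momentum $g$, the squared energy $s$ and the M{\o}ller velocity $v_\phi$ are
$$
g=g(p,q)\eqdef\sqrt{2(p^0q^0-p\cdot q-1)},\qquad s\eqdef g^2+4\le4p^0q^0,\qquad v_\phi\eqdef\frac{g\sqrt s}{p^0q^0}.
$$
Put $P=p+q$ and $P^0=p^0+q^0$. In the center-of-momentum coordinates $q'=P-p'$ and
\begin{equation}\label{pprime}
p'=AP+\frac g2\,w,\qquad
A\eqdef\frac12+\frac{g\,P\cdot w}{2\sqrt s\,(P^0+\sqrt s)},\qquad
p'^0=\frac{P^0}2+\frac{g\,P\cdot w}{2\sqrt s}.
\end{equation}

We recall some standard facts, for which see \cite{Strain}. The vector $(p'^0,p')$ is the image of $\frac12(\sqrt s,gw)$ under the boost which takes $(\sqrt s,0)$ to $(P^0,P)$, and $\vartheta\in[0,\pi]$ is the angle of deflection in the rest frame of $(P^0,P)$. Thus $\vartheta$, $dw$ and $dp/p^0$ are Lorentz invariant, and
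\begin{equation}\label{angle}
g(p',q)^2=u\,g^2,\qquad g(p',p)^2=(1-u)\,g^2,\qquad u\eqdef\cos^2(\vartheta/2).
\end{equation}
Also, the integral of a function of $(p,q,p',q')$ against $v_\phi\sigma\,dw\,dq\,dp$ does not change when $(p,q)$ and $(p',q')$ are interchanged. We call this the pre-post symmetry. It implies $\int p^\alpha Q(f,f)\,dp=0$.

Our only assumption on the cross section is that it is measurable and that
\begin{equation}\label{hyp}
0\le\sigma(g,\vartheta)\le(1+g^{-b})\,\sigma_0(\vartheta),\qquad \sigma_0\in L^1(\Sp),\qquad 1\le b<3.
\end{equation}
This covers hard spheres, Israel particles, the cross section $1/s$ of a quartic interaction, and the cutoff soft potentials with any exponent in $[0,3)$.

Initial data consist of a Riemannian $3$-manifold $(\Sigma,\bg_0)$, a symmetric tensor $k_0$ and a function $f_0\ge0$ which satisfy the constraints
\begin{equation}\label{constraints}
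\mathrm{Scal}(\bg_0)+(\tr k_0)^2-|k_0|^2=2\int f_0\,p^0dp,\qquad
\dv k_0-d\tr k_0=-\int f_0\,p\,dp.
\end{equation}
Our sign convention makes $k_0$ positive on an expanding slice. A \textit{future development} is a solution of \eqref{EB} on a spacetime with boundary $\Sigma$, which induces these data, and in which every past inextendible causal curve reaches $\Sigma$.

\subsection{A problem with collisions in a curved spacetime}
Minkowski space is stable in vacuum \cite{CK}. To our knowledge it has remained open whether it is stable as a solution of \eqref{EB}. Local existence goes back to Bancel and Choquet-Bruhat \cite{BCB}, under a restrictive regularity condition on $Q$. Lee and Rendall \cite{LR} pointed out the difficulty of extending that theory to physically motivated cross sections. The global results that we know of simplify \eqref{EB} in one of three ways:
\begin{itemize}
\item One can drop the collisions. For the massive Einstein--Vlasov system, the stability of Minkowski space is due to Lindblad and Taylor \cite{LT} for compactly supported $f_0$, and to Fajman, Joudioux and Smulevici \cite{FJS} for data which are Schwarzschild outside a compact set. Andersson and Fajman \cite{AF} proved the stability of the Milne model.
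\item One can assume spatial homogeneity. See Noutchegueme and Dongo \cite{ND}, Lee and Nungesser \cite{LN}, and the recent work of Lee, Lee and Nungesser \cite{LLN}, all for Bianchi I spacetimes.
\item One can fix the metric. Near vacuum on Minkowski space we mention Glassey \cite{Glassey} and, with a Maxwell field, Cao and Li \cite{CL}. Strain, Taylor and Velozo Ruiz \cite{STV} treat massless particles on FLRW spacetimes.
\end{itemize}

In the full system gravity acts through $\partial_pf$, so an energy estimate has to differentiate $Q$ in the momentum. In the coordinates of Glassey and Strauss \cite{GS91} the derivatives of $p'$ grow at large momenta. In the coordinates \eqref{pprime} the higher derivatives are singular at $p=q$. Guo and Strain \cite{GuoStrain} combined the two systems near a fixed Maxwellian. In our problem there is no fixed scale. At time $t$ the particles near a given point have relative momenta of size $1/t$, so the gas concentrates on the singular set.

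Chapman, Jang and Strain \cite{CJS} differentiated \eqref{pprime} exactly. They wrote $\partial p'/\partial p$ as $A$ times the identity plus terms in the directions $P$ and $w$, and from this they computed its determinant at fixed $q$ and $w$. They found that it is not bounded away from zero. We study the same map with other quantities held fixed. If $p$ and $q$ are boosted together and $w$ is suitably rotated, then the terms in the directions $P$ and $w$ cancel. If $\vartheta$ is fixed in place of $w$, then the Jacobian of $p\mapsto p'$ is at least $u^2$. It follows that $Q$ behaves like $t^{b-4}$ times a pointwise product, without any loss of derivatives or weights.

For the geometry we use the proper time from a hyperboloid. Reducing to a hyperboloidal problem goes back to Friedrich \cite{Friedrich}; see also \cite{CD}. Foliations by proper time were used for scalar fields by Q.~Wang \cite{QWang} and by J.~Wang and Yuan \cite{WY}. The decay of the curvature energy on an expanding hyperbolic background is due to Andersson and Moncrief \cite{AM}. This gauge suits a gas because its observers fall freely. They follow the long-range deflection of the particles, so the modified vector fields of \cite{FJS,LT} are not needed.

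\subsection{Outline of the paper}
We state the results in Section \ref{sec:main}. Section \ref{sec:collision} contains the calculations for the collision map and the bound for $Q$. In Section \ref{sec:local} we solve \eqref{EB} locally, and in Section \ref{sec:energy} we prove the global estimates. Section \ref{sec:hyperboloid} passes from asymptotically flat data to a hyperboloid. Appendix \ref{sec:constraints} shows that the constraints propagate.

\section{The stability of Minkowski space and of the Milne model}\label{sec:main}

Let $(\Sigma,\hz)$ be Euclidean space $\R^3$, hyperbolic space $\Hy$, or a closed oriented $3$-manifold of curvature $-1$. Fix an orthonormal frame $X_1,X_2,X_3$ whose connection coefficients are bounded with all their derivatives. We take $\partial_i$ on $\R^3$, $x^3\partial_i$ on the upper half space, and any smooth orthonormal frame in the closed case. The Sobolev spaces $H^N$ are those of $\hz$, and $H^\infty=\bigcap_NH^N$. We express $f_0$ in the $\bg_0$-orthonormal frame obtained from the $X_i$ by the Gram--Schmidt process, and we define
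\begin{equation}\label{norm}
L_j\eqdef p^0\partial_{p^j},\qquad
\|f\|_N^2\eqdef\sum_{|I|+|J|\le N}\int_\Sigma\int_{\R^3}(p^0)^{2\ell}\,|X^IL^Jf|^2\,dp\,dx.
\end{equation}
Here $X^I$ and $L^J$ are words in the vector fields, and $\ell\ge6$ is an absolute constant which is fixed in Lemma \ref{lem:kinetic}.

With $\Delta=r^2-2Mr+a^2$ and $\rho^2=r^2+a^2\cos^2\theta$, the Kerr metric is
\begin{multline}\label{kerr}
\bg_{M,a}=-\frac{\Delta}{\rho^2}\left(dx^0-a\sin^2\theta\,d\varphi\right)^2
+\frac{\sin^2\theta}{\rho^2}\left(a\,dx^0-(r^2+a^2)d\varphi\right)^2\\
+\frac{\rho^2}{\Delta}dr^2+\rho^2d\theta^2.
\end{multline}
We use the coordinates $x^1+ix^2=\sqrt{r^2+a^2}\sin\theta\,e^{i\varphi}$ and $x^3=r\cos\theta$, in which $\bg_{0,a}$ is the Minkowski metric $\eta$. Our main result is the following.

\begin{theorem}\label{thm:mink}
Assume \eqref{hyp}. There is $\varepsilon_0>0$, depending only on $b$ and $\|\sigma_0\|_{L^1}$, such that the following holds for $\varepsilon\le\varepsilon_0$. Let $(\bg_0,k_0,f_0)$ be smooth initial data on $\R^3$ with $\|f_0\|_N<\infty$ for all $N$ and
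$$
\|\bg_0-\delta\|_{C^{13}}+\|k_0\|_{C^{12}}+\|f_0\|_{12}\le\varepsilon.
$$
Suppose that on $\{|x|\ge1\}$ we have $f_0=0$ and $(\bg_0,k_0)$ is induced on $\{x^0=0\}$ by $\bg_{M,a}$, where $0\le M\le\varepsilon$ and $|a|\le\frac12$.

Then the data have a smooth future development, with $f\ge0$, which is future causally geodesically complete. It is the union of two regions. The first is vacuum and isometric to a part of Kerr outside a compact set. The second is $[t_0,\infty)\times\Hy$, and there all the conclusions of Theorem \ref{thm:milne} hold.
\end{theorem}

We deduce this from a theorem on perturbations of the flat metric $-dt^2+t^2\hz$. For $\Sigma=\Hy$ this metric describes the inside of a light cone in Minkowski space. For closed $\Sigma$ it is the Milne model.

\begin{theorem}\label{thm:milne}
Assume \eqref{hyp}. Let $\Sigma$ be $\Hy$ or a closed oriented hyperbolic $3$-manifold, and let $t_0\ge1$. Consider initial data $\bg_0=t_0^2h_0$, $k_0=t_0(h_0+\kappa_0)$ and $f_0$, where $h_0-\hz$ and $\kappa_0$ are in $H^\infty$ and $\|f_0\|_N<\infty$ for all $N$. Suppose that
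$$
\|h_0-\hz\|_{H^{10}}+\|\kappa_0\|_{H^9}+\|f_0\|_9\le\varepsilon,
$$
with $\varepsilon$ sufficiently small. Then the data have a smooth future development
$$
\bg=-dt^2+t^2h(t)\quad\text{on }[t_0,\infty)\times\Sigma,
$$
with $f\ge0$, which is future causally geodesically complete. In the orthonormal frame which is parallel along $e_0=\partial_t$ we have
\begin{equation}\label{decay}
|T_{\alpha\beta}|\lesssim\varepsilon\,t^{-3},\qquad |R_{\alpha\beta\mu\nu}|\lesssim\varepsilon\,t^{-3}(1+\log t)^3.
\end{equation}
As $t\to\infty$, $h(t)$ converges in $H^8$ to a complete metric of curvature $-1$, and $f(t,x,v/t)$ converges in $L^2(\Sigma\times\R^3_v)$.
\end{theorem}

The smallness threshold and the implicit constants may depend on $b$, $\|\sigma_0\|_{L^1}$, $t_0$, $\Sigma$ and the frame $X_i$.

\begin{remark}
Data without symmetry are easy to write down. Take a smooth superharmonic function $\psi$ which equals $1/(2|x|)$ for $|x|\ge\frac12$. It need not be radial, since it can be perturbed where its Laplacian is negative. Put $\bg_0=(1+M\psi)^4\delta$, $k_0=0$ and $f_0=\frac12\mathrm{Scal}(\bg_0)J(p)$, where $J\ge0$ is an even Schwartz function with $\int p^0J\,dp=1$. After a change of the radial coordinate, Theorem \ref{thm:mink} applies for small $M$. The radius $1$ in the theorem is a normalization, since rescaling lengths multiplies $f$ and $\sigma$ by constants.
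\end{remark}

\begin{remark}
The Kerr exterior generalizes the Schwarzschild exterior of \cite{FJS}. We do not treat the general asymptotically flat metrics which \cite{LT} allows when $\sigma=0$. Nor do we treat cross sections which have no cutoff or which grow at high energy. The condition $b<3$ says that the collision frequency $t^{b-4}$ is integrable.
\end{remark}

The proof runs as follows. In the variables $\tau=\log t$ and $v=tp$, the rescaled curvature solves a damped Maxwell system whose source is of size $1/t$. The Boltzmann equation becomes a transport equation whose nonlinear terms are integrable in $\tau$. There is also linear growth, because fast particles follow diverging geodesics of $h$. We absorb it with a weight that decreases as those particles slow down. We begin with the collision operator.

\section{The derivative and the Jacobian of the collision map}\label{sec:collision}

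Let $\iota_j$ be the $j$th coordinate vector of $\R^3$. As in \cite[Section 2]{CJS}, formula \eqref{pprime} gives
\begin{equation}\label{differential}
\frac{\partial p'}{\partial p^j}=A\,\iota_j+\frac{\partial A}{\partial p^j}\,P+\frac12\frac{\partial g}{\partial p^j}\,w,
\qquad
\frac{\partial g}{\partial p^j}=\frac1g\Big(\frac{q^0}{p^0}p^j-q^j\Big).
\end{equation}
The first lemma gives a direction in which only a multiple of $\iota_j$ remains.

\begin{lemma}\label{lem:boost}
For $p\ne q$ the vector field
$$
Y_j\eqdef p^0\partial_{p^j}+q^0\partial_{q^j}+\frac{(P\cdot w)\iota_j-w^jP}{P^0+\sqrt s}\cdot\nabla_w
$$
satisfies $Y_jp'=p'^0\iota_j$, and its flow preserves $g$ and $\vartheta$. Consequently
\begin{equation}\label{leibniz}
L_jQ(F,G)=Q(L_jF,G)+Q(F,L_jG)-\hat p^j\,Q(F,G).
\end{equation}
\end{lemma}

The rule \eqref{leibniz} is the infinitesimal form of Lorentz invariance, and we do not claim it as new. Lorentz vector fields are also used for the Boltzmann equation in \cite{CL}.

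\begin{proof}
By \eqref{differential} and its counterpart in $q$, we have $Y_jg=Y_js=0$. Also $Y_jP=P^0\iota_j$ and $Y_jP^0=P^j$. Write $d=P^0+\sqrt s$, so that $|P|^2=(P^0-\sqrt s)d$. Then
$$
Y_j(P\cdot w)=\sqrt s\,w^j+\frac{(P\cdot w)P^j}{d},\qquad\text{and so}\qquad Y_jA=\frac{g\,w^j}{2d}.
$$
Therefore
$$
Y_jp'=AP^0\iota_j+\frac{g\,w^j}{2d}P+\frac g{2d}\left((P\cdot w)\iota_j-w^jP\right)=p'^0\iota_j.
$$
Thus the flow moves $p$, $q$ and $p'$ by the same boost, and it preserves $\vartheta$ by \eqref{angle}. It moves $w$ by rotations. Hence it preserves the measure in
$$
\int Q(F,G)\,\phi\,dp=\iiint F(p)G(q)\left[\phi(p')-\phi(p)\right]g\sqrt s\,\sigma\,dw\,\frac{dq}{q^0}\frac{dp}{p^0}.
$$
So $Y_j$ applied to the integrand has integral zero. Since $L_j$ is skew-adjoint for $dp/p^0$, we obtain $L_j(p^0Q(F,G))=p^0Q(L_jF,G)+p^0Q(F,L_jG)$. This is \eqref{leibniz} for test functions $F$ and $G$. It extends to the weighted spaces used below by Proposition \ref{prop:Q} and density.
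\end{proof}

Next we compute the Jacobian of $p\mapsto p'$ at a fixed scattering angle. Its Newtonian counterpart appears in the cancellation lemma of \cite{ADVW}.

\begin{lemma}\label{lem:jac}
For every $q$, and all measurable $\sigma_0\ge0$ and $G\ge0$,
\begin{equation}\label{jac}
\int\frac{dp}{p^0}\int_{\Sp}dw\,\sigma_0(\vartheta)\,G(p')
=\int\frac{dp'}{p'^0}\,G(p')\int_0^\pi\frac{2\pi\sigma_0(\vartheta)\sin\vartheta}{\mathcal J}\,d\vartheta,
\end{equation}
where
$$
\mathcal J\eqdef u^2\left(\frac{g(p',q)^2+4}{g(p',q)^2+4u}\right)^{1/2}\ge u^2.
$$
In particular
\begin{equation}\label{jacbound}
\iint\sigma_0(\vartheta)\,u^3\,G(p')\,dw\,dp\le4(q^0)^2\,\|\sigma_0\|_{L^1}\int G\,dp.
\end{equation}
\end{lemma}

\begin{proof}
By Lorentz invariance we may take $q=0$ in \eqref{jac}. Both sides then define rotation invariant measures, so we may take $G$ radial. Put $z=p^0-1=g^2/2$. The radial part of $dp/p^0$ is $4\pi\sqrt{z(z+2)}\,dz$. For fixed $p$, the measure $dw$ induces $2\pi\sin\vartheta\,d\vartheta$. By \eqref{angle} we have $z'=p'^0-1=uz$. At fixed $\vartheta$ the Jacobian is therefore
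$$
u\left(\frac{z'(z'+2)}{z(z+2)}\right)^{1/2}=u^2\left(\frac{z'+2}{z'+2u}\right)^{1/2}=\mathcal J.
$$
For general $q$ we have $p^0/(2q^0)\le1+\frac12g(p,q)^2\le2p^0q^0$. Hence
$$
up^0\le2q^0\left(1+\tfrac12g(p',q)^2\right)\le4(q^0)^2p'^0.
$$
Now \eqref{jacbound} follows from \eqref{jac}, applied to $u^2\sigma_0$ and $p^0G$.
\end{proof}

We also need the following known inequality.

\begin{lemma}[{\cite[Lemma 3.1]{GS93}}]\label{lem:GS}
We have $|p-q|/\sqrt{p^0q^0}\le g(p,q)\le|p-q|$.
\end{lemma}

Let $\lambda\ge1$ be a parameter, and put $v=\lambda p$ and $\jb v=\sqrt{1+|v|^2}\ge p^0$. For functions of the momentum we define
$$
|F|_2\eqdef\|\jb v^6F\|_{L^2(dv)},\qquad |F|_*\eqdef|F|_2+\|\jb v^6F\|_{L^\infty}.
$$

\begin{proposition}\label{prop:Q}
Under \eqref{hyp} we have, uniformly in $\lambda\ge1$,
\begin{equation}\label{Qbound}
|Q^\pm(F,G)|_2\lesssim\lambda^{b-4}\min\left\{|F|_2|G|_*,\ |F|_*|G|_2\right\}.
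\end{equation}
\end{proposition}

\begin{proof}
Write $v_*=\lambda q$ and $v'=\lambda p'$. Since $|p|$ is an increasing concave function of $p^0-1$ which vanishes at zero, conservation of energy gives
\begin{equation}\label{subadd}
|p'|\le|p|+|q|.
\end{equation}
We claim that
\begin{equation}\label{ratio}
\Theta\eqdef\frac{\jb{v'}^6}{\jb v^6\jb{v_*}^6}\lesssim\frac{u^{3/2}}{\jb{v_*}^3}+\frac{(1-u)^{3/2}}{\jb v^3}.
\end{equation}
Interchanging $p$ and $q$ fixes $p'$ and replaces $u$ by $1-u$. So we may suppose $|q|\le|p|$. Then $p'^0\le2p^0$ and $g\le2\min\{|p|,\sqrt{p^0q^0}\}$. By Lemma \ref{lem:GS} and \eqref{angle},
$$
|p'-q|\le\sqrt u\,g\sqrt{p'^0q^0}\lesssim\sqrt u\,|p|\,q^0.
$$
Thus $\jb{v'}/\jb v\lesssim\jb{v_*}(\jb v^{-1}+\sqrt u)$. Also $\jb{v'}/\jb v\le2$ by \eqref{subadd}. Using each of these bounds three times, we get $\Theta\lesssim\jb{v_*}^{-3}(\jb v^{-3}+u^{3/2})$. This implies \eqref{ratio}, because $u$ or $1-u$ is at least $\frac12$.

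Put $\tilde F=\jb v^6|F|$ and $\tilde G=\jb v^6|G|$. By duality and the pre-post symmetry, to bound $Q^+$ it is enough to estimate
$$
\iiint v_\phi\,\sigma\,\Theta\,\tilde F(p)\,\tilde G(q)\,\phi(p')\,dw\,dq\,dv,\qquad \phi\ge0,\quad\|\phi\|_{L^2(dv)}=1.
$$

First consider $g\ge1/\lambda$. Since $v_\phi\lesssim\min\{1,g\}$, we have $v_\phi\sigma\lesssim\lambda^{b-1}\sigma_0$. The Cauchy--Schwarz inequality and \eqref{jacbound} give, for each $q$,
$$
\iint\sigma_0\,u^{3/2}\tilde F(p)\,\phi(p')\,dw\,dv\lesssim q^0|F|_2.
$$
Since $dq=\lambda^{-3}dv_*$, the first term of \eqref{ratio} contributes at most a constant times
$$
\lambda^{b-4}|F|_2\int\jb{v_*}^{-2}\tilde G\,dv_*\lesssim\lambda^{b-4}|F|_2|G|_2.
$$
The second term is the same, with $p$ and $q$ interchanged and with $\sigma_0(\pi-\vartheta)$.

Next consider $g\le1/\lambda$. Computing in the rest frame of $p$, we find
\begin{equation}\label{near}
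\sup_p\iint_{g\le1/\lambda}v_\phi\,\sigma\,dw\,dq\lesssim\int_0^{1/\lambda}g^{3-b}\,dg\lesssim\lambda^{b-4},
\end{equation}
and likewise with $p$ and $q$ interchanged. We use $\Theta\lesssim1$, and we separate $\tilde F\tilde G$ from $\phi(p')$ by the Cauchy--Schwarz inequality. By \eqref{near}, the integral of $\tilde F^2\tilde G^2$ is bounded by $C\lambda^{b-4}$ times the square of the minimum in \eqref{Qbound}. By the pre-post symmetry and \eqref{near}, the integral of $\phi(p')^2$ is bounded by $C\lambda^{b-4}$.

For $Q^-$ the region $g\le1/\lambda$ is treated in the same way, with $\phi(p)$ in place of $\phi(p')$. The other region contributes at most $C\lambda^{b-4}|F|_2\|G\|_{L^1(dv)}$.
\end{proof}

Larger weights reduce to this case. Let $\mu>0$ be a nondecreasing function of $\jb v$ with $\mu(2z)\lesssim\mu(z)$. By \eqref{subadd}, for $F,G\ge0$ we have
\begin{equation}\label{tame}
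\mu\,Q^\pm(F,G)\lesssim Q^\pm(\mu F,G)+Q^\pm(F,\mu G).
\end{equation}
Since $\partial_{v^j}=(\lambda p^0)^{-1}L_j$, the Sobolev inequality on unit balls in $v$ gives
\begin{equation}\label{sobv}
|\mu F|_*\lesssim\sum_{|J|\le2}\left|\mu\,(\lambda^{-1}L)^JF\right|_2.
\end{equation}
We will take $\lambda=1$ in the next section and $\lambda=t$ in Section \ref{sec:energy}.

\section{The local solution in Gaussian coordinates}\label{sec:local}

We use a frame which is parallel along the geodesics normal to $\Sigma$. In vacuum this is known to give a symmetric hyperbolic system \cite{ERW,FS}. Below, $\cL(\cdot)$ denotes a linear expression and $*$ a bilinear expression, both with constant coefficients.

The unknown $U=(e_i^j,k_{ij},n_{ij})$ defines vector fields $e_0=\partial_t$ and $e_i=e_i^jX_j$. Where these form a frame, let $\bg$ be the metric for which it is orthonormal, and let $D$ be the metric connection with
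$$
\Gamma_{0\mu\nu}=0,\qquad\Gamma_{ij0}=-\Gamma_{i0j}=k_{ij},\qquad\Gamma_{ijl}=\epsilon_{jlm}n_{im}.
$$
We do not yet assume that $D$ is torsion free. When it is, its curvature tensor is
\begin{multline}\label{curv}
R_{\alpha\beta\mu\nu}\eqdef e_\alpha\Gamma_{\beta\mu\nu}-e_\beta\Gamma_{\alpha\mu\nu}
+\Gamma_{\alpha\mu\gamma}\Gamma_\beta{}^\gamma{}_\nu-\Gamma_{\beta\mu\gamma}\Gamma_\alpha{}^\gamma{}_\nu\\
-\left(\Gamma_\alpha{}^\gamma{}_\beta-\Gamma_\beta{}^\gamma{}_\alpha\right)\Gamma_{\gamma\mu\nu}.
\end{multline}
With $\Pi=\frac12T-\frac16(\tr T)\bg$ we put
$$
W_{\alpha\beta\mu\nu}\eqdef R_{\alpha\beta\mu\nu}-\left(\Pi_{\alpha\mu}\bg_{\beta\nu}+\Pi_{\beta\nu}\bg_{\alpha\mu}-\Pi_{\alpha\nu}\bg_{\beta\mu}-\Pi_{\beta\mu}\bg_{\alpha\nu}\right).
$$
The term in brackets has Einstein tensor $T$. So for a solution of \eqref{EB}, $W$ is the Weyl tensor. A tensor which, like $W$ or $R$, is antisymmetric in both pairs of indices consists of the four blocks
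$$
E_{ij}=W_{0i0j},\quad B_{ij}=\tfrac12\epsilon_{jlm}W_{0ilm},\quad
B'_{ij}=\tfrac12\epsilon_{ilm}W_{lm0j},\quad E'_{ij}=\tfrac14\epsilon_{ilm}\epsilon_{jrs}W_{lmrs}.
$$
For a Weyl tensor they are symmetric and trace free, and
\begin{equation}\label{dual}
E(W)=-E'(W),\qquad B(W)=B'(W).
\end{equation}
From \eqref{curv} we read off
\begin{equation}\label{blocks}
\begin{aligned}
E(R)&=-\partial_tk-k^2,& E'(R)_{ij}&=\epsilon_{ilm}e_ln_{mj}+U*U,\\
B(R)&=\partial_tn+kn,& B'(R)_{ij}&=-\epsilon_{ilm}e_lk_{mj}+U*U.
\end{aligned}
\end{equation}
The reduced system consists of a transport equation for the frame, the equations \eqref{dual}, and the Boltzmann equation:
\begin{equation}\label{reduced}
\begin{aligned}
&\partial_te_i=-k_{ij}e_j,\\
&\partial_tk_{ij}-\epsilon_{ilm}e_ln_{mj}=U*U+\cL(T),\\
&\partial_tn_{ij}+\epsilon_{ilm}e_lk_{mj}=U*U+\cL(T),\\
&\partial_tf+\hat p^i\left(e_i-k_{ij}L_j-\epsilon_{jlm}n_{im}\hat p^lL_j\right)f=Q(f,f).
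\end{aligned}
\end{equation}
Every solution of \eqref{EB} satisfies \eqref{reduced} in Gaussian coordinates. Geometric data give data for \eqref{reduced} by taking the Gram--Schmidt frame, its Levi-Civita coefficients $n$, and $k=k_0$.

Let $\bar U$ be the flat solution. It is $(X,0,0)$ on $\R^3$, and $t^{-1}(X,\delta,\mathring n)$ for $t\ge1$ in the hyperbolic cases, where $\mathring n$ belongs to the frame $X$. Define
$$
\cN_N\eqdef\|U-\bar U\|_{H^N}+\|f\|_N.
$$
By a \textit{cone} we mean a set $\{t_0\le t\le t_1,\ \mathrm{dist}(x,x_0)+c\,A_0(t-t_0)\le r_0\}$. Here $A_0$ bounds the $\hz$-length of the $e_i$ on the set, and $c$ is a large absolute constant.

\begin{proposition}\label{prop:local}
Let data for \eqref{reduced} be given at $t_0$, with all $\cN_N$ finite and $f_0\ge0$.
\begin{enumerate}
\item There is a smooth solution on a maximal interval $[t_0,t_+)$, with $f\ge0$ and all $\cN_N$ locally bounded. If $t_+<\infty$ then $\cN_8$ is unbounded.
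\item Let $N\ge8$ and $t_1>t_0$. If $\cN_N(t_0)$ is small enough, then $t_+>t_1$ and $\cN_N\lesssim\cN_N(t_0)$ on $[t_0,t_1]$.
\item Two solutions on a cone, with finite norms there, coincide if they coincide on its base.
\item If the data on the base of a cone come from geometric data satisfying \eqref{constraints}, then in the cone $D$ is torsion free and \eqref{EB} holds.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N\ge8$ and $N'=\max\{8,N-1\}$. We expand $X^IL^JQ(F,G)$ by \eqref{leibniz}, and we apply \eqref{tame} and \eqref{Qbound} with $\lambda=1$ and $\mu=(p^0)^{\ell-6}$. The factor with fewer derivatives is measured in $\sup_x|\mu\,\cdot|_*$. By \eqref{sobv} and the Sobolev inequality in $x$, this costs four derivatives. Since $\lfloor N/2\rfloor+4\le N'$, we get
\begin{equation}\label{Qlocal}
\begin{gathered}
\|Q(F,G)\|_N\lesssim\|F\|_{N'}\|G\|_N+\|F\|_N\|G\|_{N'},\\
\|Q^\pm(|F|,|G|)\|_0+\|Q^\pm(|G|,|F|)\|_0\lesssim\|F\|_0\|G\|_4.
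\end{gathered}
\end{equation}
Also $\|T\|_{H^N}\lesssim\|f\|_N$ for every $N\ge0$.

The equations for $U-\bar U$ are symmetric hyperbolic. The transport field for $f$ is a combination of the $X_i$ and $L_j$, with coefficients linear in $U$ and polynomial in $\hat p$. We have
\begin{equation}\label{Lalgebra}
L_j\hat p^i=\delta_{ij}-\hat p^i\hat p^j,\qquad[L_i,L_j]=\hat p^iL_j-\hat p^jL_i,\qquad L_j\log p^0=\dv L_j=\hat p^j.
\end{equation}
Hence commutation and integration by parts in the norm \eqref{norm} produce only bounded functions of $p$. In each commutator the factor with fewer derivatives is bounded in $L^\infty_x$ by the Sobolev inequality.

So the classical iteration \cite[Chapter 2]{Majda} applies. Define the iterate $\nu+1$ by the linear equations whose coefficients and right sides are taken from the iterate $\nu$. The preceding estimates give
$$
\frac d{dt}\cN_N^{\nu+1}\le C_N\left(1+\cN_{N'}^\nu+\cN_{N'}^{\nu+1}\right)\left(\cN_N^\nu+\cN_N^{\nu+1}\right).
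$$
For $N=8$ this bounds the iterates on an interval determined by $\cN_8(t_0)$. By induction on $N$ they are bounded in every $\cN_N$ on the same interval. By the second line of \eqref{Qlocal}, their differences contract in the norm of order zero on a shorter interval, again determined by $\cN_8(t_0)$. The limit is a solution, which is smooth in $t$ by the equations. It satisfies $\frac d{dt}\cN_N\le C_N(1+\cN_{N'})\cN_N$. This gives the continuation criterion and (2).

For the sign, let $f_-=\max\{-f,0\}$. Then
$$
-f_-Q(f,f)\le f_-\left(Q^+(f_-,|f|)+Q^+(|f|,f_-)+Q^-(f_-,|f|)\right).
$$
By \eqref{Qlocal} we get $\frac d{dt}\|f_-\|_0^2\le C\|f_-\|_0^2$, and so $f_-=0$. For (3) we make the estimate of order zero for the difference on the sections of the cone. The lateral boundary term has the good sign when $c$ is large, and $Q$ and $T$ are local in $(t,x)$. Part (4) is proved in Appendix \ref{sec:constraints}.
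\end{proof}

It remains to find estimates which do not deteriorate with time.

\section{The upper-bound of the energy}\label{sec:energy}

In this section we prove Theorem \ref{thm:milne}. We work with the solution of \eqref{EB} given by Proposition \ref{prop:local}. All its norms $\cN_N$ are finite, which justifies the integrations by parts below. Put
\begin{gather*}
\tau=\log t,\qquad\tilde e_i=te_i,\qquad\tilde n=tn,\qquad\kappa_{ij}=tk_{ij}-\delta_{ij},\\
\cE=t^2E'(R),\qquad\cB=t^2B'(R),\qquad\Psi=(\cE,\cB),\qquad\cT_{\alpha\beta}=t^2T_{\alpha\beta}.
\end{gather*}
The frame $\tilde e_i$ is orthonormal for $h$. We regard $\kappa$, $\Psi$ and $\cT$ as tensors on $\Sigma$ with these components, and $\partial_\tau$ acts on the components. Let $\nabla$ and $\Rm$ be the connection and the curvature of $h$. Let $\Rm_0$ be the parallel tensor of constant curvature $-1$, and $(\curl F)_{ij}=\epsilon_{ilm}\nabla_lF_{mj}$.

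\begin{lemma}\label{lem:equations}
Let $S_1$ denote terms $\kappa*\kappa+\cL(\cT)$, and let $S_2$ denote terms $\kappa*\Psi+\kappa*\cT+\cL(\cT,\nabla\cT)$. Then
\begin{gather}
\curl\kappa=-\cB,\qquad\dv\kappa=\nabla\tr\kappa+\cL(\cT),\qquad\Rm=\Rm_0+\cL(\cE,\kappa)+\kappa*\kappa,\label{gauss}\\
\partial_\tau\tilde e_i=-\kappa_{ij}\tilde e_j,\qquad\partial_\tau\tilde n=-\kappa\tilde n+\cB^\top,\label{frame}\\
\partial_\tau\kappa+\kappa=\cE+S_1,\qquad\partial_\tau\tr\kappa+\tr\kappa=S_1,\label{riccati}\\
\partial_\tau\cE+\cE-\curl\cB=S_2,\qquad\partial_\tau\cB+\cB+\curl\cE=S_2.\label{maxwell}
\end{gather}
\end{lemma}

\begin{proof}
The identities \eqref{gauss} are the Codazzi equation, the momentum constraint and the Gauss equation. Next, \eqref{frame} and \eqref{riccati} follow from \eqref{reduced}, \eqref{blocks} and \eqref{dual}, since $B(R)=B'(R)^\top$ and $\tr\cE=\cT_{00}$.

The second Bianchi identity gives $\frac12\epsilon_{ilm}\partial_tR_{lm\mu\nu}=\epsilon_{ilm}(D_lR)_{0m\mu\nu}$. We expand the right side, using that $D_{e_l}e_0=k_{lj}e_j$ and that the normal part of $D_{e_l}e_j$ is $k_{lj}e_0$. With $tk=\delta+\kappa$ we find, for the blocks of $R$,
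\begin{align*}
t\partial_tE'+2E'-\left(E^\top-(\tr E)\delta\right)&=\curl B+\kappa*R,\\
t\partial_tB'+2B'+\left(B^\top-(\tr B)\delta\right)&=\curl E+\kappa*R.
\end{align*}
Up to terms $\cL(T)$, these blocks are symmetric and trace free and satisfy \eqref{dual}. Multiplying by $t^2$ gives \eqref{maxwell}.
\end{proof}

We turn to the Boltzmann equation. For a tensor $F$ on $\Sigma$ which also depends on $p$, let $\nabla F$ be the horizontal covariant derivative. It is obtained by replacing $\tilde e_i$ with $\tilde e_i-\epsilon_{jlm}\tilde n_{im}p^l\partial_{p^j}$, and it satisfies $\nabla p=0$. Put
$$
v=tp,\qquad y=t\hat p,\qquad Z_j=t^{-1}L_j=p^0\partial_{v^j},
$$
and from now on take $\partial_\tau$ at fixed $v$. Then the Boltzmann equation reads
\begin{equation}\label{boltz}
\bT f=t\,Q(f,f),\qquad\bT\eqdef\partial_\tau+\hat p^l\nabla_l-\kappa_{lm}y^lZ_m.
\end{equation}
For a constant $K$ and for $i+j\le9$ we define the weights
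\begin{equation}\label{weights}
\omega\eqdef\frac{t\jb v}{t+\jb v},\qquad m_{i,j}\eqdef\jb v^6\Big(1+\frac{\jb v}t\Big)^K\omega^{18-2i-j}.
\end{equation}
Note that $\frac12\le\omega\le t$ and $|y|\le2\omega$. Our energies are
$$
\cG\eqdef\|\kappa\|_{H^9(h)}+\|\Psi\|_{H^8(h)},\qquad
\cF^2\eqdef\sum_{i+j\le9}\iint m_{i,j}^2\,|\nabla^iZ^jf|^2\,dv\,d\mathrm{vol}_h.
$$
Here $\nabla^iZ^jf$ is the full tensor with $i$ horizontal and $j$ vertical derivatives. On a bounded time interval every $m_{i,j}$ is comparable to $(p^0)^{K+6}$, and so we set $\ell=K+6$. Since $dp=t^{-3}dv$, we have
\begin{equation}\label{Tbound}
\|\cT\|_{H^9(h)}\lesssim t^{-1}\cF.
\end{equation}

We will argue under the assumption
\begin{equation}\label{rough}
\tfrac12\hz\le h\le2\hz,\qquad\cG\le1.
\end{equation}
The scalar embeddings $H^1\subset L^6$ and $W^{1,6}\subset L^\infty$ then hold for $h$ with uniform constants. By Kato's inequality, $H^2(h)\subset L^\infty$ for tensors. Parallel transport acts on $v$ by rotations, so the same argument gives, for any radial weight $m$,
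\begin{equation}\label{sobx}
\sup_x\|mF\|_{L^2(dv)}\lesssim\sum_{r\le2}\|m\nabla^rF\|_{L^2(dv\,d\mathrm{vol}_h)}.
\end{equation}
By \eqref{gauss} we also have $\|\Rm-\Rm_0\|_{H^8(h)}\lesssim\cG$.

\begin{lemma}\label{lem:kinetic}
There is an absolute constant $K$ such that, under \eqref{rough},
$$
\frac d{d\tau}\cF^2\lesssim\left(\cG+t^{b-3}\cF\right)\cF^2.
$$
\end{lemma}

\begin{proof}
We first compute the commutators. The operators $\nabla$ and $Z$ commute, up to the order of the indices, and $[\partial_\tau,Z]=-|\hat p|^2Z$. A rotation field in $p$ has the form $y*Z$. So the Ricci identity, together with \eqref{frame} and $\cB=-\curl\kappa$, gives
$$
[\nabla,\nabla]F=\Rm*(F,\,y*ZF),\qquad[\partial_\tau,\nabla]F=\kappa*\nabla F+\nabla\kappa*(F,\,y*ZF).
$$
Let $\pi$ denote polynomials in $\hat p$. By \eqref{Lalgebra} we have $Z\hat p=t^{-1}\pi$, $Zy=\pi$ and $y*[Z,Z]=\pi*Z$. Therefore
\begin{align*}
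[\bT,\nabla]F&=\kappa*\nabla F+\left(\nabla\kappa,\ \hat p*\Rm\right)*(F,\,y*ZF),\\
[\bT,Z]F&=-|\hat p|^2ZF+t^{-1}\pi*\nabla F+\kappa*\pi*ZF.
\end{align*}
All $Z$ derivatives of $\pi$ are bounded, and $|Z^j\hat p|\lesssim\omega/t$ for all $j\ge0$. By induction, $|[\bT,\nabla^iZ^j]f|$ is at most an absolute constant times a sum of terms
\begin{align}
&\left(\omega/t+|\kappa|\right)|\nabla^iZ^{j'}f|,&&j'\le j,\label{c1}\\
&t^{-1}|\nabla^{i+1}Z^{j'}f|,&&j'\le j-1,\label{c2}\\
&\omega\left(|\nabla^r\kappa|+(\omega/t)|\nabla^{r-1}\Rm|\right)|\nabla^{i-r}Z^{j'}f|,&&1\le r\le i,\quad j'\le j+1.\label{c3}
\end{align}

Next we derive the energy identity. For a scalar $G$ we have
$$
\frac d{d\tau}\iint G\,dv\,d\mathrm{vol}_h=\iint\bT G\,dv\,d\mathrm{vol}_h.
$$
Indeed, $\hat p^l\nabla_lG$ has integral zero, and $-\kappa_{lm}v^l\partial_{v^m}G$ has the same integral as $(\tr\kappa)G$, which accounts for the change of volume. We take $G=m_{i,j}^2|\nabla^iZ^jf|^2$. From \eqref{weights},
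$$
\bT\log m_{i,j}\le-(K-18)\frac\omega t+C_K|\kappa|.
$$
So the weights contribute at most $-(K-18)\mathcal Y+C_K\cG\cF^2$ to $\frac12\frac d{d\tau}\cF^2$, where
$$
\mathcal Y\eqdef\sum_{i+j\le9}\iint\frac\omega t\,m_{i,j}^2\,|\nabla^iZ^jf|^2\,dv\,d\mathrm{vol}_h.
$$

The weights were chosen so that
$$
t^{-1}m_{i,j}=(\omega/t)\,m_{i+1,j-1},\qquad\omega\,m_{i,j}=m_{i-1,j+1}.
$$
Hence the first part of \eqref{c1}, the term \eqref{c2}, and the part of \eqref{c3} which contains $\Rm_0$ together contribute at most $C_1\mathcal Y$. The constant $C_1$ is absolute, and in particular it is independent of $K$. We fix $K=18+C_1$, so that these terms are absorbed.

The other commutator terms contribute at most $C\cG\cF^2$. For \eqref{c1}, and for \eqref{c3} with $r\le7$, we put the coefficient in $L^\infty$. For \eqref{c3} with $r\ge8$ we put the coefficient in $L^2$. We then apply \eqref{sobx} to the other factor, which has at most two derivatives. This is allowed because $\omega\,m_{i,j}\lesssim m_{i-r+2,j+1}$.

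Lastly we estimate the collisions. The operator $Q$ commutes with rotations, so $\nabla$ satisfies the product rule on $Q$. With \eqref{leibniz}, this bounds $|\nabla^iZ^jQ(f,f)|$ by a sum of terms $Q^\pm(F_1,F_2)$, where
$$
F_1=|\nabla^{i_1}Z^{j_1}f|,\qquad F_2=|\nabla^{i_2}Z^{j_2}f|,\qquad i_1+i_2=i,\qquad j_1+j_2\le j.
$$
We use \eqref{tame} with $\lambda=t$ and $\mu=m_{i,j}/\jb v^6$, whose doubling constant is independent of $t$. Since \eqref{Qbound} is symmetric, we may suppose that $\mu$ falls on $F_1$. There are two cases.
\begin{enumerate}
\item If $i_2+j_2\le5$, then $\sup_x|F_2|_*\lesssim\cF$ by \eqref{sobv} and \eqref{sobx}. The $L^2_x$ norm of $|\mu F_1|_2$ is at most $C\cF$, because $m_{i,j}\lesssim m_{i_1,j_1}$.
\item If $i_2+j_2\ge6$, then $i_1+j_1\le3$ and $m_{i,j}\lesssim m_{i_1+2,j_1+2}$. So $\sup_x|\mu F_1|_*\lesssim\cF$, and we put $|F_2|_2$ in $L^2_x$.
\end{enumerate}
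In both cases \eqref{Qbound} gives $\|m_{i,j}\nabla^iZ^j(tQ(f,f))\|_{L^2}\lesssim t^{b-3}\cF^2$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:milne}]
By the hypothesis and \eqref{gauss}, we have $\cG+\cF\lesssim\varepsilon$ at $t_0$. Consider the largest interval starting at $t_0$ on which
\begin{equation}\label{boot}
\tfrac12\hz\le h\le2\hz,\qquad\cG\le\varepsilon^{1/2}t^{-1/2},\qquad\cF\le\varepsilon^{1/2}.
\end{equation}
Since $b<3$, Lemma \ref{lem:kinetic} and Gronwall's inequality give $\cF\lesssim\varepsilon$. Then \eqref{Tbound} gives
$$
\|S_1\|_{H^9(h)}+\|S_2\|_{H^8(h)}\lesssim\cG^2+t^{-1}\cF\lesssim\varepsilon e^{-\tau}.
$$

We apply $\nabla^r$ to \eqref{maxwell} for $r\le8$. The commutator with $\partial_\tau$ has $L^2$ norm at most $C\cG^2$, and so does the term from the change of volume. The commutator with $\curl$ is a sum of terms $\nabla^{r'}\Rm*\nabla^{r-1-r'}\Psi$. The two principal terms cancel after an integration by parts. Thus, with norms in $L^2(h)$,
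$$
\Big(\frac d{d\tau}+1\Big)\|\nabla^r\Psi\|\lesssim\|\nabla^{r-1}\Psi\|+\varepsilon e^{-\tau},
$$
where the first term on the right is absent for $r=0$. By induction,
\begin{equation}\label{Psi}
\|\nabla^r\Psi\|\lesssim\varepsilon e^{-\tau}(1+\tau)^{r+1},\qquad r\le8.
\end{equation}
In the same way \eqref{riccati} gives $\|\kappa\|+\|\tr\kappa\|_{H^9(h)}\lesssim\varepsilon e^{-\tau}(1+\tau)^2$.

For a tensor $F$ with one distinguished index, integration by parts gives
$$
\|\nabla F\|^2\le\|\curl F\|^2+\|\dv F\|^2+C\|\Rm\|_{L^\infty}\|F\|^2.
$$
We apply this to $\nabla^r\kappa$, with an index of $\kappa$ distinguished. Commuting the derivatives and using \eqref{gauss}, we get
$$
\|\nabla^{r+1}\kappa\|\lesssim\|\nabla^r\cB\|+\|\nabla^{r+1}\tr\kappa\|+\|\nabla^r\cT\|+\|\kappa\|_{H^r(h)},\qquad r\le8.
$$
It follows that $\cG\lesssim\varepsilon t^{-1}(1+\log t)^9$. By \eqref{frame}, $|h-\hz|\lesssim\varepsilon$. For small $\varepsilon$ all the bounds in \eqref{boot} are improved, so they hold on $[t_0,t_+)$.

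Now we return to the norms of Section \ref{sec:local}. The components of a tensor satisfy $\tilde e_iF=\nabla_iF+\tilde n*F$. By \eqref{frame}, the matrices $\tilde e$, $\tilde e^{-1}$ and $\tilde n$ are bounded. Suppose that they are bounded in $C^{r-1}$, where $1\le r\le6$. Then the components of $\kappa$ and $\cB$ have $C^r$ norm at most $C\cG$, which is integrable in $\tau$. So \eqref{frame} gives a bound in $C^r$. The same induction in $H^r$, for $r\le8$, shows that $\|\kappa\|_{H^8}\lesssim\cG$ and that $\tilde e-X$ and $\tilde n-\mathring n$ are bounded in $H^8$, uniformly in time. For functions of $p$ the formula for $\tilde e_iF$ has the additional term $\tilde n*\hat p*LF$. Therefore $\cF$ bounds $\|f\|_8$ on bounded time intervals. So $\cN_8$ is bounded on such intervals, and $t_+=\infty$ by Proposition \ref{prop:local}.

The bounds \eqref{decay} follow from \eqref{Tbound}, \eqref{Psi} and the Sobolev inequality. By \eqref{frame}, $\tilde e-X$ converges in $H^8$, and hence so does $h-\hz$. The limit of $h$ is comparable to $\hz$, and it has curvature $-1$ by \eqref{gauss}. From \eqref{boltz} we have $\|\partial_\tau f\|_{L^2}\lesssim(t^{-1}+\cG+t^{b-3})\cF$. This is integrable in $\tau$, so $f(t,x,v/t)$ converges.

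On a bounded time interval a causal curve has finite $\hz$-length. Since $\hz$ is complete, every past inextendible causal curve reaches $t=t_0$, and $t\to\infty$ along every future inextendible one. Consider a future causal geodesic with tangent $\xi^\alpha e_\alpha$ and affine parameter $\varsigma$. Since $|\kappa|<1$, we have $d\xi^0/d\varsigma=-k_{ij}\xi^i\xi^j\le0$. Thus $dt/d\varsigma=\xi^0$ is bounded, and the geodesic is future complete.
\end{proof}

This settles the problem to the future of a hyperboloid. In the next section we produce such a hyperboloid from the data of Theorem \ref{thm:mink}.

\section{The passage to a hyperboloid}\label{sec:hyperboloid}

We choose a hyperboloid of large radius. It is then almost flat over the support of the matter, and a short evolution is enough to reach it.

\begin{proof}[Proof of Theorem \ref{thm:mink}]
\textit{The short evolution.} Multiply the initial value of $U-\bar U$ by a cutoff which equals $1$ for $|x|\le7$. Then $\cN_{12}\lesssim\varepsilon$. We call the time variable $x^0$, and we fix a small absolute constant $d\in(0,1)$. Proposition \ref{prop:local} gives a solution of \eqref{reduced} for $0\le x^0\le d$, with $\cN_{12}\lesssim\varepsilon$. By the equations, the same bound holds when some of the twelve derivatives are time derivatives. By the Sobolev inequality, $U-\bar U$ is $O(\varepsilon)$ in $C^{10}$. Likewise, at each spacetime point the derivatives of $f$ of order at most $9$ are $O(\varepsilon)$ in $L^2((p^0)^{2\ell}dp)$.

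By part (4) of the proposition, \eqref{EB} holds for $|x|\le6$. Let $\Phi$ be the normal exponential map of $\{x^0=0\}$ in Kerr. By part (3), we have $f=0$ and $\bg=\Phi^*\bg_{M,a}$ for $2\le|x|\le6$. On this set $\Phi-\mathrm{id}=O(M)$ in every $C^r$ norm. We push the solution forward by $\mathrm{id}+\chi_0(\Phi-\mathrm{id})$, where $\chi_0=0$ for $|x|\le2$ and $\chi_0=1$ for $|x|\ge3$, and we extend it by Kerr. This gives a solution of \eqref{EB} on
$$
\mathcal U=\{0\le x^0<d/2\}\cup\{x^0\ge0,\ |x|>4\}.
$$
It has the given data, it equals $(\bg_{M,a},0)$ for $|x|>4$, and $\|\bg-\eta\|_{C^{10}(\mathcal U)}\lesssim\varepsilon$.

\textit{The hyperboloid.} Let $\chi\ge0$ be smooth, with $\chi(r)=0$ for $r\le5$ and $\chi(r)=1$ for $r\ge6$. Put
$$
z^0=x^0-\int_5^r\frac{2Mr\chi}{\Delta}\,dr,\qquad\varphi_*=\varphi-\int_5^r\frac{2Mar\chi}{(r^2+a^2)\Delta}\,dr.
$$
Define $z\in\R^3$ as we defined $x$, with $\varphi_*$ in place of $\varphi$. Then $|z|=|x|$, and the two coordinate systems agree for $|x|\le5$. For $r\ge6$, substitution in \eqref{kerr} gives the outgoing Kerr--Schild form
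$$
\bg=-(dz^0)^2+|dz|^2+\frac{2Mr}{\rho^2}\,\zeta\otimes\zeta,\qquad
\zeta=dz^0-\frac{\rho^2\,dr}{r^2+a^2}-a\sin^2\theta\,d\varphi_*.
$$
Let $t_0=100/d$ and $\hat z=z^0-d/4+t_0$, and define
$$
\varrho=\sqrt{\hat z^2-|z|^2},\qquad\cH=\{\varrho=t_0,\ \hat z>0\}.
$$
On $\cH$ we have $x^0\ge z^0\ge d/4$, and $x^0<d/2$ where $|x|\le5$. So the closed region $\cD$ between $\{x^0=0\}$ and $\cH$ lies in $\mathcal U$.

The flat metric in the coordinates $(z^0,z)$ is $-d\varrho^2+\varrho^2\hz$, where $\hz$ is the metric of $\Hy$. For $\varrho$ near $t_0$ and large $|z|$, we write $O(|z|^\beta)$ for a tensor which has this bound, together with all its covariant derivatives, in the metric $d\varrho^2+\hz$. The functions $\hat z$ and $z^i$ are $O(|z|)$. Hence a symbol of order $\beta$ in $z$ is $O(|z|^\beta)$, and
$$
\hat z-|z|=\frac{\varrho^2}{\hat z+|z|}=O(|z|^{-1}).
$$
Polar coordinates on $\Hy$ show that a one-form pulled back from $\Sp$ by $z/|z|$ is $O(|z|^{-1})$. Also $|z|-r$ is a symbol of order $-1$. Therefore
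$$
\zeta=d(\hat z-|z|)+d(|z|-r)+\frac{a^2\sin^2\theta}{r^2+a^2}\,dr-a\,\frac{z^1dz^2-z^2dz^1}{r^2+a^2}=O(|z|^{-1}).
$$
So $\bg$ differs from the flat metric by $M\cdot O(|z|^{-3})$. The radial volume element of $\Hy$ is comparable to $|z|\,d|z|$ at infinity, so this difference is square integrable with all its derivatives. On the remaining compact set we use the $C^{10}$ bound. We conclude that $\cH$ is spacelike, that its induced data $h_0-\hz$ and $\kappa_0$ lie in $H^\infty$, and that
$$
\|h_0-\hz\|_{H^{10}}+\|\kappa_0\|_{H^9}\lesssim\varepsilon.
$$

The restriction of $f$ to $\cH$ has compact spatial support. To express it in the Gram--Schmidt frame of $\cH$, we compose it with a smooth field of Lorentz transformations which is bounded in $C^9$ on that support. This preserves $dp/p^0$ and changes $p^0$ by a bounded factor. Differentiating the composition produces spacetime derivatives, boosts $L_j$, and rotations $\hat p^iL_j-\hat p^jL_i$. Hence all the norms $\|f|_{\cH}\|_N$ are finite, and $\|f|_{\cH}\|_9\lesssim\varepsilon$.

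\textit{The development.} Theorem \ref{thm:milne} now gives a solution on $[t_0,\infty)\times\Hy$, which we attach to $\cD$ along $\cH$. Near each point of $\cH$, the solution on $\mathcal U$ can be written in Gaussian coordinates based on $\cH$. By part (3) of Proposition \ref{prop:local} it agrees there with the new solution. So the union is smooth.

Causal curves cross $\cH$ in one direction only. In $\cD$ the function $x^0$ is monotone along them, and $|dx|\le2|dx^0|$. Hence every past inextendible causal curve reaches $\{x^0=0\}$, and we have a future development.

A future inextendible causal geodesic which meets $[t_0,\infty)\times\Hy$ is future complete by Theorem \ref{thm:milne}. Any other one stays in $\cD$, and $x^0\to\infty$ along it. It therefore lies in the Kerr region from some point on. There its Killing energy is constant and comparable to $dx^0/d\varsigma$. So this geodesic is also future complete, and the theorem is proved.
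\end{proof}

\appendix

\section{The propagation of the constraints}\label{sec:constraints}

In this appendix we show that the reduced system implies the Einstein equations. For the vacuum case see also \cite{FS}.

\begin{proof}[Proof of Proposition \ref{prop:local} (4)]
The $e_i$ solve a linear ordinary differential equation, so they remain a frame. Let $S$ be the torsion of $D$. The first equation in \eqref{reduced} says that $S(e_0,e_i)=0$. For the blocks of $W$ we put
$$
\mathsf a=\tr E,\qquad\mathsf b=\tr B,\qquad\mathsf x_l=\epsilon_{lij}E_{ij},\qquad\mathsf y_l=\epsilon_{lij}B_{ij}.
$$
Let $G_{\beta\nu}$ be the Einstein tensor formed from $\bg^{\alpha\mu}W_{\alpha\beta\mu\nu}$, and let $C_{\alpha\beta\mu\nu}$ be the cyclic sum of $W_{\alpha\beta\mu\nu}$ over its first three indices. Then $R$ has Einstein tensor $G+T$ and the same cyclic sum $C$. From \eqref{dual} we compute
\begin{equation}\label{GC}
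\begin{gathered}
G_{00}=-\mathsf a,\qquad G_{0l}=-G_{l0}=\mathsf y_l,\qquad G_{jl}=\mathsf a\,\delta_{jl}-\epsilon_{jlm}\mathsf x_m,\\
C_{1230}=-\mathsf b,\qquad C_{123l}=\mathsf x_l,\\
\tfrac12\epsilon_{mij}C_{0ij0}=-\mathsf x_m,\qquad\tfrac12\epsilon_{mij}C_{0ijl}=\mathsf b\,\delta_{ml}+\epsilon_{mlr}\mathsf y_r.
\end{gathered}
\end{equation}
It is enough to show that $\mathcal Z=(S,\mathsf a,\mathsf b,\mathsf x,\mathsf y)$ vanishes.

Initially $S=0$, because $k$ is symmetric and $n$ comes from the Levi-Civita connection of $\bg_0$. The blocks $E'(R)$ and $B'(R)$ are then given by the Gauss and Codazzi formulas. So $E'(W)$ is symmetric and $B'(W)$ is trace free. The constraints \eqref{constraints} say that $E'(W)$ is trace free and $B'(W)$ is symmetric. By \eqref{dual}, $\mathcal Z=0$ on the base of the cone.

We write $\equiv$ for equality up to terms linear in $\mathcal Z$ with smooth coefficients. The Bianchi identities for a connection with torsion concern its curvature $R^D$. They say that the cyclic sum of $DS$ equals that of $R^D$, and that the cyclic sum of $DR^D$ vanishes, both up to terms containing $S$. By \eqref{curv},
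$$
R^D_{\alpha\beta\mu\nu}=R_{\alpha\beta\mu\nu}+S_{\alpha\beta}{}^\gamma\,\Gamma_{\gamma\mu\nu}.
$$
Since $C\equiv0$, the first identity gives $D_{[\gamma}S_{\alpha\beta]}\equiv0$. In particular $\partial_tS\equiv0$. The second identity then gives
\begin{equation}\label{bianchi}
D_{[\gamma}R_{\alpha\beta]\mu\nu}\equiv0.
\end{equation}

For each $\alpha$, the field $\Gamma_{\alpha j\beta}p^\beta\partial_{p^j}$ generates Lorentz transformations, so it preserves $dp/p^0$. We multiply the Boltzmann equation by $p^\mu$ and integrate by parts. This gives $D_\alpha T^{\alpha\mu}=0$, whether or not $S$ vanishes. Contracting \eqref{bianchi} twice therefore gives $D^\nu G_{\gamma\nu}\equiv0$. Antisymmetrizing it gives $D_{[\gamma}C_{\alpha\beta\mu]\nu}\equiv0$. By \eqref{GC} these equations are
\begin{align*}
\partial_t\mathsf a+e_l\mathsf y_l&\equiv0,&\partial_t\mathsf y_j+e_j\mathsf a-\epsilon_{jlm}e_l\mathsf x_m&\equiv0,\\
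\partial_t\mathsf b-e_l\mathsf x_l&\equiv0,&\partial_t\mathsf x_j-e_j\mathsf b+\epsilon_{jlm}e_l\mathsf y_m&\equiv0.
\end{align*}
Together with $\partial_tS\equiv0$, they form a homogeneous linear symmetric hyperbolic system for $\mathcal Z$. Hence $\mathcal Z=0$ in the cone.
\end{proof}

\end{document}
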